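\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\oG}{\overline{G}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[A sharp criterion for stochastic homogenization]{A sharp criterion for the stochastic homogenization of radial nonconvex Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B27}
\keywords{stochastic homogenization, nonconvex Hamilton-Jacobi equation, radial Hamiltonian, counterexample, viscosity solution}

\begin{document}

\begin{abstract}
In every dimension $d\geq2$, we determine the continuous coercive profiles $\varphi$ for which $\varphi(|p|)-V(x,\omega)$ homogenizes in all stationary ergodic media. They are exactly those that satisfy the monotonicity condition of Qian, Tran and Yu and of Gao, suitably stated for continuous functions. For any other profile, homogenization fails for some smooth mixing potentials of arbitrarily small size. This disproves a conjecture of Qian, Tran and Yu and a conjecture of Gao. We also treat uneven Hamiltonians, and we confine the failure to an explicit set of energy levels.
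\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Let $H(p,x,\omega)$ be a coercive, stationary ergodic Hamiltonian and let $u^\epsilon$ be the viscosity solution of
\begin{equation}\label{HJ}
u^\epsilon_t+H(Du^\epsilon,\tfrac x\epsilon,\omega)=0\ \text{ in }\RR^d\times(0,\infty),\qquad u^\epsilon(\cdot,0,\omega)=u_0. \tag{$\mathrm{HJ}^\epsilon$}
\end{equation}
We say that $H$ \emph{homogenizes} if there is a deterministic $\overline H$ such that, for each $u_0\in\mathrm{BUC}(\RR^d)$, almost surely $u^\epsilon$ converges locally uniformly to the solution of $\overline u_t+\overline H(D\overline u)=0$ with the same datum. Our question is which radial Hamiltonians $\varphi(|p|)-V(x,\omega)$ homogenize for every potential $V$.

\subsection{Overview}
\subsubsection{The literature}
Convex Hamiltonians homogenize by the work of Souganidis \cite{So} and of Rezakhanlou and Tarver \cite{RT}. The quasiconvex case is due to Davini and Siconolfi \cite{DS} for $d=1$ and to Armstrong and Souganidis \cite{AS} for all $d$; see also \cite{G1}. No convexity is needed when $d=1$ \cite{ATY2,G2}. For $d\geq2$, Ziliotto \cite{Zi} found a counterexample, and Feldman and Souganidis \cite{FS} showed that every Hamiltonian $G(p)$ with a strict saddle point gives rise to one.

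Radial Hamiltonians have no strict saddle point. Armstrong, Tran and Yu \cite{ATY1} homogenized $(|p|^2-1)^2-V$. Qian, Tran and Yu \cite{QTY} treated $\varphi(|p|)-V$ when the successive local minima of $\varphi$ decrease and its successive local maxima increase, and they conjectured that every coercive $\varphi$ can be allowed. Gao \cite{G} extended their theorem to uneven and inseparable min-max combinations of stably paired quasiconvex and quasiconcave Hamiltonians, under a corresponding monotonicity condition (M). He conjectured that (M) can be removed \cite[Conjecture 1]{G}. We show that both conjectures are false, and that in the radial case the monotonicity condition is necessary as well as sufficient.

The closest precedent for our strategy is the recent work of Jin \cite{Jin} on \emph{viscous} quasiconvex equations. There a periodic example of Kosygina and Yilmaz \cite{KY} creates a saddle in the effective Hamiltonian, and the medium of \cite{FS} is superposed at a larger scale. That saddle is caused by the diffusion, and the inviscid equation in \cite{Jin} does homogenize.

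\subsubsection{The difficulties and the key ideas}
We also create a saddle by a periodic potential, but the mechanism has to be of first order. A local minimum of $\varphi$ gives a sphere of minima in the variable $p$. We must raise the effective Hamiltonian across this sphere in one direction, while keeping it low in two nearby directions.

A small pit in the potential forces subsolutions to leave the sphere. If $\varphi$ takes a lower value inside the sphere, a linear function can get past the pit after a compactly supported change, in which its gradient turns along the sphere over many scales (Lemma \ref{valley}). Turning requires a little extra room, which a small positive potential provides. At a strict minimum we provide this room only outside a narrow cone. A row of such pits then blocks the direction of the cone and lets two neighboring directions pass (Section \ref{s3}).

At a flat or irregular minimum there may be room in every direction, so we argue by contradiction (Section \ref{s4}). Inserting pits at a larger scale costs a small range of slopes. If no saddle exists, this loss is recovered automatically. The insertion can then be repeated until the pits fill most of a line, which is impossible.

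\subsection{The assumptions and main results}
A \emph{profile} is a function $\varphi\in C([0,\infty))$ with $\varphi(r)\to\infty$ as $r\to\infty$. The positive results concern
\begin{equation}\label{H}
H(p,x,\omega)=\varphi(\Psi(p,x,\omega))-V(x,\omega)
\end{equation}
under the following assumptions. The radial case is $\Psi=|p|$.
\begin{enumerate}
\item[(A1)] $\Psi$ and $V$ are jointly measurable and stationary under an ergodic measure preserving action of $\RR^d$ on $(\Omega,\mathcal F,\mathbb P)$.
\item[(A2)] $\Psi\geq0$ is quasiconvex in $p$, and $\Psi\to\infty$ as $|p|\to\infty$, uniformly in $(x,\omega)$.
\item[(A3)] For each $R$, the functions $\Psi$ and $V$ are bounded and uniformly continuous in $(p,x)\in B_R\times\RR^d$, uniformly in $\omega$.
\end{enumerate}

\begin{definition}\label{well}
A number $m$ is a \emph{raised well} of $\varphi\in C([0,\infty))$ if there are $0\leq r_0<r_1<r_2$ with
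\[
\varphi(r_0)<m=\min_{[r_1,r_2]}\varphi<\min\{\varphi(r_1),\varphi(r_2)\}.
\]
It is a \emph{lowered peak} if $-m$ is a raised well of $-\varphi$. We write $E(\varphi)$ for the set of all raised wells and lowered peaks.
\end{definition}

Suppose that $\varphi$ has finitely many strictly monotone branches. Then $E(\varphi)=\emptyset$ means that the successive local minima are nonincreasing and the successive local maxima are nondecreasing, the extremum at $r=0$ included. This is the monotonicity condition of \cite{QTY,G}.

\begin{definition}\label{unstable}
A function $G\in C(\RR^d)$ is \emph{unstable} if the following holds for every $A>0$. There are a stationary mixing potential $V$ with $|V|\leq A$, smooth in $x$ with uniformly bounded derivatives of each order, a vector $p_*$, numbers $\mu_1<\mu_2$ and a deterministic sequence $\epsilon_k\to0$ such that, for $H=G(p)-V$ and $u_0(x)=p_*\cdot x$, almost surely
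\[
\limsup_{k\to\infty}u^{\epsilon_{2k+1}}(0,1,\omega)\leq-\mu_2<-\mu_1\leq\liminf_{k\to\infty}u^{\epsilon_{2k}}(0,1,\omega).
\]
\end{definition}

In this situation $u^\epsilon(0,1,\cdot)$ does not even converge in law. By Lemma \ref{local} below, a gap persists when $p_*\cdot x$ is truncated at a large height. So $H$ does not homogenize.

\begin{theorem}\label{main}
Let $d\geq2$ and let $\varphi$ be any profile.
\begin{enumerate}
\item[(i)] If $E(\varphi)=\emptyset$, then \eqref{H} homogenizes whenever (A1)--(A3) hold.
\item[(ii)] If $E(\varphi)\neq\emptyset$, then $\varphi(|p|)$ is unstable.
\end{enumerate}
In particular, $\varphi(|p|)-V$ homogenizes for all $V$ satisfying (A1) and (A3) if and only if $E(\varphi)=\emptyset$.
\end{theorem}

\begin{remark}
The profile $\varphi(r)=\max\{r-2,\min\{4-r,r\}\}$ has the raised well $1$, so it disproves the conjecture of \cite{QTY}. Moreover
$\varphi(|p|)-V=\max\{\check H_2,\min\{\hat H_2,\max\{\check H_1,\hat H_1\}\}\}$, where
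\[
\check H_1=|p|-V,\quad \hat H_1=-|p|-V,\quad \hat H_2=4-|p|-V,\quad \check H_2=|p|-2-V.
\]
These pieces are ordered and stably paired as required in \cite{G}, with contacts at $|p|=0,2,3$. Hence \cite[Conjecture 1]{G} fails already for two pairs. A polynomial example of instability is $2|p|^6-9|p|^4+12|p|^2$.
\end{remark}

For profiles with finitely many branches, part (i) is essentially known from \cite{QTY,G}. We derive it from a statement with no monotonicity assumption. Let $v_\lambda$ be the bounded solution of
\begin{equation}\label{disc}
\lambda v_\lambda+H(p+Dv_\lambda,x,\omega)=0\quad\text{in }\RR^d.
\end{equation}
Let $H^-(p)$ and $H^+(p)$ be the lower and upper limits of $-\lambda v_\lambda(0)$ as $\lambda\to0$. They are almost surely constant, because the $v_\lambda$ are stationary and uniformly Lipschitz. Let $V_-$ and $V_+$ be the essential infimum and supremum of $V(0,\cdot)$.

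\begin{theorem}\label{levels}
Let $\varphi$ be any profile and assume (A1)--(A3). If $H^-(p)<\mu<H^+(p)$, then the open interval $(\mu+V_-,\mu+V_+)$ meets $E(\varphi)$.
\end{theorem}

At a strict well, the negative result needs no symmetry. A convex body is called strictly convex if its boundary contains no segment.

\begin{theorem}\label{uneven}
Let $d\geq2$, let $G\in C(\RR^d)$ be coercive and let $K$ be a strictly convex body. Suppose that $G=m$ on $\partial K$, that $G>m$ on $\mathcal N\setminus\partial K$ for an open set $\mathcal N\supset\partial K$, and that $G<m$ somewhere in $K$. Then $G$ is unstable. The same holds with both inequalities reversed.
\end{theorem}

\begin{corollary}\label{cor}
Let $d\geq2$ and let $\Psi(p)$ be continuous, coercive and strictly quasiconvex, with $\min\Psi=0$. Let $\varphi$ be a profile whose local extrema are all strict. Then $\varphi(\Psi(p))-V$ homogenizes for all $V$ satisfying (A1) and (A3) if and only if $E(\varphi)=\emptyset$.
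\end{corollary}

Our potentials have long range correlations. We make no claim about media with a finite range of dependence, for which positive results can be found in \cite{AC,FS}.

\section{Preliminaries}

From now on $G\in C(\RR^d)$ satisfies $|G(p)|\to\infty$ as $|p|\to\infty$. Both signs are allowed because the substitution
\begin{equation}\label{flip}
(u,\ G(p),\ V)\longmapsto(-u,\ -G(-p),\ -V)
\end{equation}
preserves viscosity solutions, and hence instability. Differential inequalities are understood in the viscosity sense, and $D^+$, $D^-$ denote the superdifferential and the subdifferential. We use the comparison principle for Lipschitz solutions and three known facts.

\begin{enumerate}
\item[(F1)] \cite{LPV,Ev} Let $W$ be continuous and periodic. For each $p$ there is a unique number $\oG_W(p)$ for which $G(Du)-W=\oG_W(p)$ has a Lipschitz solution with $u-p\cdot x$ periodic. It is continuous in $p$, and it is nonincreasing and $1$-Lipschitz in $W$. If $u-p\cdot x$ is bounded and Lipschitz and $G(Du)-W\leq\mu$ (resp.\ $\geq\mu$), then $\oG_W(p)\leq\mu$ (resp.\ $\geq\mu$).
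\item[(F2)] \cite{AS}, \cite[Section 2]{G1} Let $F(p,x,\omega)$ be quasiconvex, uniformly coercive and as in (A1), (A3). For each $p$ there is a number $\overline F(p)$ such that, almost surely, the solutions of \eqref{disc} for $F$ satisfy $\sup_{B_{R/\lambda}}|\lambda v_\lambda+\overline F(p)|\to0$ for all $R$. The effective Hamiltonian of $F(-p,x,\omega)$ is $\overline F(-p)$ \cite[Lemma 6]{G}.
\item[(F3)] \cite[Propositions 1 and 7]{G} Under (A1)--(A3), if $H^-(p)=H^+(p)$ for all $p$, then $H$ homogenizes.
\end{enumerate}

\begin{lemma}\label{local}
Let $H(p,x)$ be uniformly continuous on $B_r\times\RR^d$ for each $r$, and let $\varpi$ be its modulus of continuity in $p$ on $B_{L+2}$. Let $R\geq2L$, and let $u,v$ be $L$-Lipschitz.
\begin{enumerate}
\item[(i)] If $u$ is a subsolution and $v$ a supersolution of $w_t+H(Dw,x)=0$ in $B_{Rt_0}\times(0,t_0)$, and $u\leq v$ at $t=0$, then $(u-v)(0,t_0)\leq t_0\varpi(2L/R)$.
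\item[(ii)] If $u$ is a subsolution and $v$ a supersolution of $\lambda w+H(Dw,x)=0$ in $B_{R/\lambda}$, and $|\lambda u|,|\lambda v|\leq L$, then $\lambda(u-v)(0)\leq\varpi(2L/R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add $\frac{2L}R\sqrt{\iota^2+|x|^2}$ to $v$. Add also $t\varpi(2L/R)$ in case (i) and $\varpi(2L/R)/\lambda$ in case (ii). The result is a supersolution that dominates $u$ on the (parabolic) boundary. Compare, and let $\iota\to0$.
\end{proof}

The next lemma is a version of periodic homogenization that is uniform in the slow variable and in time.

\begin{lemma}\label{two}
Let $W_0,W_1$ be continuous and periodic with the same periods. Set $W_\theta=(1-\theta)W_0+\theta W_1$ and $\mathcal H(p,\theta)=\oG_{W_\theta}(p)$. For each $L$ there is a sequence $\delta_n\to0$ with the following property. Let $\Theta:\RR^d\to[0,1]$ be $L$-Lipschitz. Suppose that on each unit ball $V(x)=W_{\Theta(x)}(nx+y)$, where $y$ may depend on the ball. Then for $|p|\leq L$ the solutions of
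\[
u_t+G(Du)-V=0,\qquad \overline u_t+\mathcal H(D\overline u,\Theta(x))=0
\]
with datum $p\cdot x$ satisfy $|u-\overline u|\leq\delta_n(1+t)$.
\end{lemma}

\begin{proof}
By coercivity, $\overline u$ has a Lipschitz constant $L'$ that is independent of $t$, $\Theta$ and $p$. Both solution operators are contractions in the uniform norm. By telescoping over unit time intervals, it suffices to show that two solutions with a common $L'$-Lipschitz datum differ by $o(1)$ on $\RR^d\times[0,1]$ as $n\to\infty$, uniformly in the datum, $\Theta$ and $V$.

Suppose this fails along a sequence. Translate so that the discrepancy occurs at $x=0$, and normalize the data to vanish there. Along a subsequence the data, the functions $\Theta_n$ and the solutions $u_n,\overline u_n$ converge locally uniformly. Let $\Theta=\lim\Theta_n$. By stability, $\lim\overline u_n$ solves the second equation with this $\Theta$. So does $\lim u_n$, by the perturbed test function argument of \cite{Ev}: near $(x_0,t_0)$ a test function $\phi$ is replaced by $\phi+n^{-1}v(nx+y_n)$, where $v$ is the periodic corrector for $W_{\Theta(x_0)}$ at $D\phi(x_0,t_0)$. Uniqueness of Lipschitz solutions gives a contradiction.
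\end{proof}

Suppose in particular that $W_0,W_1,\Theta$ are $\ZZ^d$-periodic and $V(x)=W_{\Theta(x)}(nx)$. If $|p|\leq L$ and $U-p\cdot x$ is bounded and Lipschitz, then
\begin{equation}\label{reit}
\mathcal H(DU,\Theta(x))\leq\mu\ \text{ in }\RR^d\quad\Longrightarrow\quad\oG_V(p)\leq\mu+\delta_n.
\end{equation}
Indeed, $\overline u\geq U-C-\mu t$, while $u(0,t)/t\to-\oG_V(p)$.

\begin{definition}\label{saddle}
A \emph{saddle} for $G$ consists of a continuous periodic function $W$, numbers $\nu\geq\max W$ and $\mu$, and two closed segments $I,J\subset\RR^d$ that meet, such that
\[
\begin{aligned}
\oG_W&\leq\mu\ \text{ at the endpoints of }I, &\qquad G-\nu&\leq\mu\ \text{ on }I,\\
\oG_W&>\mu\ \text{ on }J, & G-\nu&>\mu\ \text{ at the endpoints of }J.
\end{aligned}
\]
Its \emph{size} is $\nu-\min W$. These inequalities force both segments to have positive length.
\end{definition}

We show in Section \ref{s6} that saddles of arbitrarily small size make $G$ unstable.

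\section{An explicit saddle at a strict well}\label{s3}

\subsection{Subsolutions with slowly turning gradients}
Rotation on a logarithmic scale is a classical device; compare John \cite{John}. We use it to open a valley in the graph of a linear function.

\begin{lemma}\label{valley}
For $L,\eta>0$ there are $\sigma\in(0,\frac12)$ and $R>2$ with the following property. For $i=1,2$ let $\gamma_i$ be a curve of length at most $L$ from $q$ to $q^i$, and let $z\in[q^1,q^2]$. Then there is a Lipschitz function $U$, equal to $q\cdot x$ for $|x|\geq R$, such that each $\xi\in D^+U(x)$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $|\xi-z|\leq\eta$;
\item[(b)] $|x|>2\sigma$, and $|\xi-Q|\leq\eta$ for some $Q\in\gamma_1\cup\gamma_2$.
\end{enumerate}
If $\gamma_1=\{q\}$, then in (b) either $\xi=q$, or else $|x|<R$ and $Q\cdot x>q\cdot x$.
\end{lemma}

\begin{proof}
Let $R=2e^{L/\eta}$. Parametrize $\gamma_i$ by a map $Q_i(r)$ that equals $q^i$ for $r\leq2$, equals $q$ for $r\geq R$, and is $\eta$-Lipschitz as a function of $\log r$. Set
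\[
v_i(x)=Q_i(|x|)\cdot x\quad(i=1,2),\qquad v_0(x)=z\cdot x+\tfrac\eta2(1-|x|^2).
\]
For $i=1,2$ and $y\to x$,
\[
|v_i(y)-v_i(x)-Q_i(|x|)\cdot(y-x)|=|(Q_i(|y|)-Q_i(|x|))\cdot y|\leq(\eta+o(1))|y-x|.
\]
So every element of $D^+v_i(x)$ lies within $\eta$ of $Q_i(|x|)$. In $B_2$ we have $z\cdot x\leq\max\{v_1,v_2\}\leq z\cdot x+2L|x|$. We may therefore define
\[
U=\max\{v_0,v_1,v_2\}\ \text{ in }B_2,\qquad U=\max\{v_1,v_2\}\ \text{ outside }\overline B_1.
\]
The function $v_0$ attains the maximum only in $\overline B_1$, and it does so on all of $\overline B_{2\sigma}$ if $\sigma=\sigma(L,\eta)$ is small. If $v_i$ attains the maximum at $x$, then $D^+U(x)\subset D^+v_i(x)$. Taking the smallest such $i$ gives all the assertions.
\end{proof}

\subsection{The periodic potential and a supersolution}

\begin{proposition}\label{strict}
Let $K$ be a strictly convex body in $\RR^d$, $d\geq2$. Suppose that $G=m$ on $\partial K$, that $G>m$ on $\mathcal N\setminus\partial K$ for an open set $\mathcal N\supset\partial K$, and that $\min_KG<m$. Then $G$ has saddles of arbitrarily small size.
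\end{proposition}

\begin{proof}
\underline{Step 1: the geometry.} After adding a constant and translating $p$, we have $m=0$, $0\in\operatorname{int}K$ and $G(0)<0$. After a rotation and a dilation, $e_1$ is a point of $\partial K$ nearest to $0$. Thus $\overline B_1\subset K\subset\{p_1\leq1\}$. The support function $h(x)=\max_{p\in K}p\cdot x$ satisfies $h(x)\geq|x|$. By strict convexity it is $C^1$ away from $0$, with $Dh(x)\in\partial K$. Also $Dh(x)=e_1$ exactly when $x$ is a positive multiple of $e_1$.

Fix $\beta\in(0,1)$ so small that $\mathcal N$ contains $Z=(1-\beta)e_1+\beta K$ and all the sets $r\,\partial K$ with $|r-1|\leq\beta$. Let
\[
J=[(1-\tfrac\beta2)e_1,(1+\tfrac\beta2)e_1].
\]
Let $A>0$ be any number such that $G(0)<-A$ and $G>A$ at the endpoints of $J$. The chord $I=K\cap(be_1+\RR e_2)=[q^-,q^+]$ shrinks to $e_1$ as $b\uparrow1$. Fix $b\in(1-\frac\beta2,1)$ such that $G\leq A$ on $I$. Then $I$ meets $J$. We shall find a periodic $W$ with
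\begin{equation}\label{goal}
|W|\leq A,\qquad\oG_W(q^\pm)\leq0,\qquad\oG_W>0\ \text{ on }J.
\end{equation}
This is a saddle of size at most $2A$, with $\nu=A$ and $\mu=0$.

Let $\gamma^\pm$ be the arc of $\partial K\cap\operatorname{span}(e_1,e_2)$ that starts at $q^\pm$, moves away from $e_1$ and ends at a negative multiple of $q^\pm$. Write $\mathcal C_\kappa=\{x:|x|-x_1\leq\kappa|x|\}$. We claim that for some $\kappa\in(0,\frac12)$,
\begin{equation}\label{cone}
Q\cdot x\leq q^\pm\cdot x\qquad\text{for all }Q\in\gamma^\pm,\ x\in\mathcal C_{2\kappa}.
\end{equation}
Write $q^+=be_1+te_2$ with $t>0$. The inequality for $\gamma^+$ holds at $x=te_1-be_2$, because $\gamma^+$ lies on one side of the line $\RR q^+$. It holds at $x=te_1+(1-b)e_2$, because the only part of the planar boundary beyond the line through $e_1$ and $q^+$ is the short arc between these points. The two vectors span a planar cone with $e_1$ in its interior, and $x_3,\dots,x_d$ play no role. The arc $\gamma^-$ is treated in the same way. This proves \eqref{cone}.

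For $x\neq0$ put $P(x)=(1-\beta)e_1+\beta Dh(x)\in Z$. Unless $x$ is a positive multiple of $e_1$, this point lies in $\mathcal N\cap\operatorname{int}K$. By compactness there is $a\in(0,A)$ with
\begin{equation}\label{a}
\inf_{x\notin\mathcal C_\kappa}G(P(x))>2a.
\end{equation}

\underline{Step 2: one pit.} Choose $\eta$ so that $G\leq a$ within distance $\eta$ of $\partial K$ and $G\leq-A$ on $\overline B_\eta$. Apply Lemma \ref{valley} with $q=q^\pm$, $\gamma_1=\{q^\pm\}$, $\gamma_2=\gamma^\pm$ and $z=0$. We obtain $U^\pm$, with common constants $\sigma$ and $R$. Take a continuous $g:\RR^d\to[-A,a]$, supported in $B_{R+1}$, such that
\begin{gather*}
g=-A\text{ on }\overline B_\sigma,\qquad g\geq0\text{ outside }B_{2\sigma},\qquad g\leq0\text{ on }\mathcal C_\kappa,\\
g=a\text{ on }\{2\sigma\leq|x|\leq R\}\setminus\mathcal C_{2\kappa}.
\end{gather*}
Then
\begin{equation}\label{sub}
G(DU^\pm)\leq g\quad\text{in }\RR^d.
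\end{equation}
Indeed, in case (a) of the lemma $G(\xi)\leq-A$. In case (b), either $\xi=q^\pm$ and $G(\xi)=0\leq g(x)$, or \eqref{cone} shows that $g(x)=a\geq G(\xi)$.

\underline{Step 3: a row of pits.} Let $\Lambda=\{0\}\times N\ZZ^{d-1}$ and set
\[
W^0(x)=\sum_{y\in\Lambda}g(x-y),\qquad\rho(x)=\min_{y\in\Lambda}h(x-y)\geq|x_1|.
\]
Take $N$ so large that $y$ is the only minimizer when $x\in B_{R+1}(y)$. Then $W^0(x)=g(x-y)$ for every $x$ and every minimizer $y$. We construct a Lipschitz, $\Lambda$-periodic $w$ and a number $\delta>0$ with
\begin{equation}\label{super}
G(Dw)\geq W^0+\delta\quad\text{in }\RR^d.
\end{equation}

Let $\zeta=\sigma\min\{\beta,(1-\beta)\kappa\}$. Since $h(e_1)=1$ and $Dh(e_1)=e_1$, we have $h(Te_1+y)-T\to0$ as $T\to\infty$, uniformly for bounded $y\perp e_1$. Fix $T>R+1$ such that $\rho\leq T+\zeta/2$ on $\{x_1=T\}$. By \eqref{a} we can fix $s\in(0,\beta)$ so small that
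\[
s(2T+1)<\zeta/2,\qquad(1-s)Z\subset\mathcal N,\qquad G((1-s)P(x))\geq2a\ \text{ for }x\notin\mathcal C_\kappa.
\]
Choose $\delta\in(0,a)$ such that $G\geq\delta$ on $(1-s)Z$ and on $r\,\partial K$ for $1+s\leq r\leq1+\beta$.

Let $f$ be the convex function with $f(0)=0$ and with slopes $1-\zeta/\sigma$ on $(0,\sigma)$, $1+s$ on $(\sigma,T+1)$ and $1+\beta$ on $(T+1,\infty)$. Then $f(r)\geq\max\{r-\zeta,0\}$. Put $F=(1-\beta)x_1+\beta\rho$ and
\[
w=\begin{cases}\min\{(1-s)F,\,f(\rho)\}&\text{if }x_1<T,\\ f(\rho)&\text{if }x_1\geq T.\end{cases}
\]
On $\{x_1=T\}$ we have $f(\rho)\leq T-\zeta/2+s(T+1)<(1-s)T\leq(1-s)F$. So $w=f(\rho)$ near this hyperplane, and $w$ is Lipschitz.

Let $\xi\in D^-w(x)$. By periodicity we may assume that $\rho(x)=h(x)$ and $W^0(x)=g(x)$. Recall that $\rho\leq h$ everywhere.

\emph{Case 1: $x_1<T$ and $w(x)=(1-s)F(x)$.} The convex function $(1-s)((1-\beta)x_1+\beta h)$ touches $w$ from above at $x$. Hence $\xi\in(1-s)Z$, and $\xi=(1-s)P(x)$ if $x\neq0$. If $x\in\mathcal C_\kappa$, then $g(x)\leq0$ and $G(\xi)\geq\delta$. Otherwise $G(\xi)\geq2a\geq g(x)+\delta$.

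\emph{Case 2: all other points.} We first check that $x\neq0$ and $g(x)\leq0$. This is clear if $x_1\geq T$. If $x_1<T$, then $\max\{\rho-\zeta,0\}\leq f(\rho)<(1-s)F$ at $x$. So $F(x)>0$, whence $x\neq0$, and
\[
(1-\beta)(|x|-x_1)\leq\rho(x)-F(x)<\zeta\leq(1-\beta)\kappa\sigma.
\]
Thus $x\in B_\sigma\cup\mathcal C_\kappa$, where $g\leq0$. Now $f\circ h$ touches $w$ from above at $x$, so $\xi=rDh(x)$ with $r\in\partial f(h(x))$. If $h(x)\leq\sigma$, then $g(x)=-A$, and $G(\xi)\geq0$ because $|r-1|\leq\beta$. If $h(x)>\sigma$, then $1+s\leq r\leq1+\beta$ and $G(\xi)\geq\delta$. This proves \eqref{super}.

\underline{Step 4: periodization.} For a large $M$ let $W=\sum_{j\in\ZZ}W^0(\cdot-jMe_1)$. Add to $q^\pm\cdot x$ a translate of $U^\pm-q^\pm\cdot x$ at each pit. By \eqref{sub} and (F1), $\oG_W(q^\pm)\leq0$.

Let $re_1\in J$. We have $w\geq(1-\beta)x_1$ for $x_1\leq0$ and $w\geq(1+\beta)x_1-C$ for $x_1\geq0$. So $\tilde w=w-rx_1$ satisfies $\tilde w\geq\frac\beta2|x_1|-C$, and it is bounded on $\{|x_1|\leq R+1\}$, uniformly in $r$. Consider
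\[
rx_1+\min_{j\in\ZZ}\tilde w(x-jMe_1).
\]
If $M$ is large, only the index $j$ attains the minimum on $\{|x_1-jM|\leq R+1\}$. Hence $W(x)=W^0(x-jMe_1)$ for every $x$ and every minimizing $j$. By \eqref{super} and (F1), $\oG_W(re_1)\geq\delta$. This proves \eqref{goal}.
\end{proof}

\section{The existence of saddles for radial Hamiltonians}\label{s4}

\begin{proposition}\label{radial}
Let $d\geq2$ and $G(p)=\varphi(|p|)$, where $\varphi$ is continuous and $|\varphi(r)|\to\infty$. If $\varphi$ has a raised well, then $G$ has saddles of arbitrarily small size.
\end{proposition}

A planar saddle gives a saddle in $\RR^d$ if $W$ is extended independently of $x_3,\dots,x_d$. So we take $d=2$ in this section.

\subsection{Some preparations}
Let $r_0,r_1,r_2$ be as in Definition \ref{well}. By continuity we may assume $r_0>0$. Let $c_0$ minimize $\varphi$ on $[r_1,r_2]$. For any small $A>0$ we can add a constant to $\varphi$ so that
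\[
\varphi(c_0)=-A/2,\qquad\varphi(r_0)<-A,\qquad\varphi(r_1)>0,\qquad\varphi(r_2)>0.
\]
For small $\mu\geq0$ let $S_\mu=[c_-(\mu),c_+(\mu)]$ be the component of $\{\varphi\leq\mu\}$ that contains $c_0$, and write $c_\pm=c_\pm(0)$. Then $\varphi(c_\pm)=0$, and $S_\mu\downarrow S_0$ as $\mu\downarrow0$. Each endpoint of $S_\mu$ is a limit of points where $\varphi>\mu$. We choose, in this order:
\begin{enumerate}
\item $b_-\in(r_1,c_-)$ and $b_+\in(c_+,r_2)$ with $\varphi(b_\pm)>0$ and $\varphi>-A/4$ on $[b_-,c_-]\cup[c_+,b_+]$;
\item $\nu\in(0,A/4)$ with $\varphi(b_\pm)>2\nu$;
\item $s_0\in(b_-,c_-)$ and $c\in(c_-,c_+)$ with $\varphi\leq\nu$ on $[s_0,c_-]$ and $c^2-s_0^2<r_0^2$;
\item $\eta\in(0,r_0)$ with $s_1:=s_0+\eta<c_-<c-\eta$, $c+\eta<c_+$, and $\varphi\leq-A$ on $[r_0-\eta,r_0+\eta]$;
\item $\mu_0\in(0,\nu)$ with $c_-(\mu_0)>s_1$.
\end{enumerate}
Thus $S_\mu\subset(s_1,b_+)$ for $0\leq\mu\leq\mu_0$. Let
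\[
\Gamma=\{p:|p|=c,\ |p_1|\leq s_0\},
\]
which is a union of two arcs, and let $\Gamma^\eta$ be its closed $\eta$-neighborhood.

Let $\mathcal P$ be the class of continuous, $\ZZ^2$-periodic functions $W:\RR^2\to[-A,0]$ that are even in each variable and satisfy $W\leq-A/2$ on $\{x_2=0\}$. For $W\in\mathcal P$ the function $\oG_W$ is also even in each variable. Put
\[
\ell(W)=\big|\{x_1\in[0,1]:(x_1,0)\notin\operatorname{int}\{W=-A\}\}\big|.
\]
We call $W$ \emph{transparent at level $\mu$} if for each $s\in[-s_1,s_1]$ there is $t>0$ with $|(s,t)|\in S_\mu$ and $\oG_W(s,t)\leq\mu$.

\begin{lemma}\label{apriori}
Let $W\in\mathcal P$ and $0\leq\mu\leq\mu_0$. Let $q=(s,t)$ satisfy $s\geq b_-$, $|q|\leq b_+$ and $\oG_W(q)\leq\mu$. Then
\[
|q|\in S_\mu\qquad\text{and}\qquad s\leq b_-+(b_+-b_-)\ell(W).
\]
\end{lemma}

\begin{proof}
We may assume $t\geq0$. Suppose that $|q|\notin S_\mu$. Pick $r$ strictly between $|q|$ and $S_\mu$ with $\varphi(r)>\mu$. If $|q|<r$, set $t_2=-t_1=\sqrt{r^2-s^2}$. If $|q|>r$, set $t_2=\sqrt{b_+^2-s^2}$, and set $t_1=\sqrt{r^2-s^2}$ when $s\leq r$ and $t_1=-t_2$ when $s>r$. In all cases $t_1\leq t\leq t_2$ and $G(s,t_i)>\mu$. By choice (1), $G>-A/4$ on $\{s\}\times[t_1,t_2]$.

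Let $f'$ be $1$-periodic with mean $t$, equal to $t_2$ on an initial part of $(0,1)$ and to $t_1$ on the rest. The function $sx_1+f(x_2)$ has convex corners only on $\{x_2\in\ZZ\}$, where $W\leq-A/2$. Since $W\leq0$ and $\mu<A/4$, it is a supersolution at a level strictly above $\mu$. This contradicts (F1), so $|q|\in S_\mu$.

Let $u$ be the solution in (F1) at $q$. Since $|q|<b_+$, the function $u(x)-b_+|x-y|$ attains its maximum for each fixed $y$. A maximum at $x\neq y$ would give $\varphi(b_+)\leq\mu+W(x)\leq\mu$, which is false. Hence $u$ is $b_+$-Lipschitz. Almost everywhere in $\operatorname{int}\{W=-A\}$ we have
\[
\varphi(|Du|)\leq\mu-A<-A/2=\min_{[b_-,b_+]}\varphi.
\]
So $u$ is locally $b_-$-Lipschitz in that open set. The bound on $s=u(e_1)-u(0)$ follows by integrating along the axis.
\end{proof}

\subsection{The inductive steps}
The first step inserts new pits and retains only the slopes $|s|\leq s_0$. The second recovers the slopes $|s|\leq s_1$.

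\begin{lemma}\label{insert}
There is $\vartheta\in(0,1)$ with the following property. If $W\in\mathcal P$ is transparent at a level $\mu\in[0,\mu_0]$ and $\delta>0$, then some $W''\in\mathcal P$ satisfies
\[
\oG_{W''}\leq\mu+\delta\ \text{ on }\Gamma,\qquad\ell(W'')\leq(1-\vartheta)\ell(W).
\]
\end{lemma}

\begin{proof}
\underline{Step 1: dilution.} Let $p\in\Gamma^\eta$ with $p_2>0$. Then $|p_1|\leq s_1$, so transparency gives $t>0$ such that $q=(p_1,t)$ satisfies $|q|\in S_\mu$ and $\oG_W(q)\leq\mu$. By choice (4) there is $\iota\in(0,1)$, independent of $p$, such that $t'=(p_2-\iota t)/(1-\iota)$ is positive and $|(p_1,t')|\in S_0$. Since $t$ and $t'$ are both positive, $G\leq\mu$ on the segment from $q$ to $(p_1,t')$.

Let $\Theta:\RR\to[0,1]$ be Lipschitz, even and $1$-periodic, equal to $1$ near $\ZZ$ and to $0$ where $\operatorname{dist}(\cdot,\ZZ)\geq\iota/4$. Let $f'=t$ where $\operatorname{dist}(\cdot,\ZZ)<\iota/2$ and $f'=t'$ elsewhere. Then $U=p_1x_1+f(x_2)$ differs from $p\cdot x$ by a periodic function.

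We apply \eqref{reit} with $W_0=0$ and $W_1=W$. Where $\Theta(x_2)>0$ we have $DU=q$, and $\mathcal H(q,\theta)\leq\oG_W(q)\leq\mu$ because $\theta W\geq W$. Where $\Theta(x_2)=0$ the Hamiltonian is $G$, and $D^+U$ lies in the segment above. So for large $n$ the potential $W'(x)=\Theta(x_2)W(nx)$ satisfies $\oG_{W'}(p)\leq\mu+\delta/2$ for all such $p$. Clearly $W'\in\mathcal P$ and $\ell(W')=\ell(W)$. By symmetry,
\[
\oG_{W'}\leq\mu+\delta/2\quad\text{on }\Gamma^\eta.
\]

\underline{Step 2: new pits.} Let $q^1,q^2$ be the endpoints of the upper arc of $\Gamma$. By choice (3), the chord $[q^1,q^2]$ contains a point $z$ with $|z|=r_0$. For $q$ on this arc, apply Lemma \ref{valley} with $L=\pi c$ and with the subarcs from $q$ to $q^1$ and $q^2$. Set $\vartheta=\sigma/(4R)$. This number does not depend on $q$, $W$, $\mu$ or $\delta$. The function $U(4Rx)/(4R)$ equals $q\cdot x$ outside $B_{1/4}$. Repeating this modification of $q\cdot x$ around each point of $\ZZ^2$ gives a function $\tilde U$.

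Let $\chi$ be a Lipschitz function of $\operatorname{dist}(x,\ZZ^2)$ with values in $[0,1]$, equal to $1$ up to distance $\vartheta$ and to $0$ from distance $2\vartheta$ on. We apply \eqref{reit} to $\tilde U$ with $W_0=W'$, $W_1=-A$ and $\Theta=\chi$. Let $\xi\in D^+\tilde U(x)$. In case (a) of Lemma \ref{valley}, $\mathcal H(\xi,\chi(x))\leq G(\xi)+A\leq0$. In case (b), $\chi(x)=0$ and $\xi\in\Gamma^\eta$, so $\mathcal H(\xi,\chi(x))\leq\mu+\delta/2$. Hence, for large $n'$,
\[
W''(x)=(1-\chi(x))W'(n'x)-A\chi(x)
\]
satisfies $\oG_{W''}\leq\mu+\delta$ on the upper arc. It belongs to $\mathcal P$, so the bound holds on all of $\Gamma$.

Finally, $W''(x)=-A$ whenever $\chi(x)=1$ or $W'(n'x)=-A$. Therefore $\ell(W'')\leq(1-2\vartheta+2/n')\ell(W')$, and we take $n'\geq2/\vartheta$.
\end{proof}

\begin{lemma}\label{recover}
Suppose that $G$ has no saddle of size at most $2A$. If $W\in\mathcal P$, $0\leq\mu\leq\mu_0$ and $\oG_W\leq\mu$ on $\Gamma$, then $W$ is transparent at level $\mu$.
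\end{lemma}

\begin{proof}
We have $G-\nu\leq\mu$ on the annulus $\mathcal A=\{s_0\leq|p|\leq c_+(\mu)\}$, and $G-\nu>\mu$ on the circles $|p|=b_\pm$. Let $I\subset\mathcal A$ be a segment with $\oG_W\leq\mu$ at its endpoints, and let $J$ be a segment that meets $I$ and has its endpoints on those circles. Since there is no saddle, $\oG_W\leq\mu$ somewhere on $J$. We use this twice.

First let $q^\pm=(s_0,\pm\sqrt{c^2-s_0^2})$, $I=[q^-,q^+]$ and $J=[b_-e_1,b_+e_1]$. We obtain a point $s'e_1\in J$ with $\oG_W(s'e_1)\leq\mu$. By Lemma \ref{apriori}, $s'\in S_\mu$, so $s'>s_1$.

Next let $s\in(s_0,s_1]$, $I=[q^+,s'e_1]\subset\mathcal A$ and $J=\{p_1=s,\ |p|\leq b_+\}$. We obtain $(s,t)\in J$ with $\oG_W(s,t)\leq\mu$. Again $|(s,t)|\in S_\mu$. In particular $t\neq0$, and by symmetry we may take $t>0$. The slopes $|s|\leq s_0$ are covered by $\Gamma$, and the remaining negative slopes by symmetry.
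\end{proof}

\subsection{A summary}
\begin{proof}[Proof of Proposition \ref{radial}]
Suppose that there is no saddle of size at most $2A$. Choose $N$ with $(b_+-b_-)(1-\vartheta)^N<s_0-b_-$. The constant $-A/2$ belongs to $\mathcal P$, and the circle $|p|=c_0$ shows that it is transparent at level $0$. Starting from it, apply Lemmas \ref{insert} and \ref{recover} alternately, $N$ times each, with $\delta=\mu_0/N$. We obtain $W\in\mathcal P$ with $\oG_W\leq\mu_0$ on $\Gamma$ and $\ell(W)\leq(1-\vartheta)^N$. Lemma \ref{apriori}, at a point of $\Gamma$ with $s=s_0$, gives
\[
s_0\leq b_-+(b_+-b_-)(1-\vartheta)^N<s_0.
\]
This is a contradiction. Since $A$ can be taken arbitrarily small, the proposition follows.
\end{proof}

\section{The energy levels at which homogenization can fail}\label{s5}

In this section we prove Theorem \ref{levels}. By ergodicity, after discarding an invariant null set, $\inf_xV=V_-$ and $\sup_xV=V_+$ for every $\omega$. Fix $p$ and $\mu$, and put $\alpha=\mu+V_-$, $\beta=\mu+V_+$. For $\varrho\in X:=C([\alpha,\beta];[0,\infty))$ consider the quasiconvex Hamiltonian
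\[
F_\varrho(q,x,\omega)=\Psi(q,x,\omega)-\varrho(\mu+V(x,\omega)).
\]
The next lemma uses the Barron-Jensen property \cite{BJ} together with the reflection $q\mapsto-q$, as in \cite{QTY,G}.

\begin{lemma}\label{sandwich}
If $\overline{F_\varrho}(p)=0$, then
\[
\min_{s\in[\alpha,\beta]}\big(\varphi(\varrho(s))-s\big)\leq H^-(p)-\mu\leq H^+(p)-\mu\leq\max_{s\in[\alpha,\beta]}\big(\varphi(\varrho(s))-s\big).
\]
\end{lemma}

\begin{proof}
Let $w_\lambda$ solve \eqref{disc} for $F_\varrho$, and fix $R,\delta>0$. By (F2), almost surely $|\lambda w_\lambda|\leq\delta$ in $B_{R/\lambda}$ for small $\lambda$. Let $x$ lie in this ball and let $\xi\in D^-w_\lambda(x)$. The equation gives $F_\varrho(p+\xi,x,\omega)\geq-\delta$. On the other hand, $F_\varrho(p+Dw_\lambda,\cdot,\omega)\leq\delta$ almost everywhere in the ball, and $\xi$ is a convex combination of limits of gradients at points tending to $x$. Quasiconvexity then gives $F_\varrho(p+\xi,x,\omega)\leq\delta$. With $s=\mu+V(x,\omega)$, we conclude that
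\begin{equation}\label{value}
H(p+\xi,x,\omega)=\mu+\varphi(\varrho(s))-s+o(1),
\end{equation}
where the error tends to $0$ with $\delta$, uniformly. Let $k$ be the minimum in the statement. Then $w_\lambda-(\mu+k-o(1))/\lambda$ is a supersolution of \eqref{disc} for $H$ in $B_{R/\lambda}$. Apply Lemma \ref{local}(ii), and let $\lambda\to0$, $R\to\infty$ and $\delta\to0$. This gives $H^-(p)\geq\mu+k$.

For the upper bound, let $\tilde w_\lambda$ solve \eqref{disc} for $F_\varrho(-q,x,\omega)$ at $-p$. Its effective value is also $0$, by (F2). If $\xi\in D^+(-\tilde w_\lambda)(x)$, then $-\xi\in D^-\tilde w_\lambda(x)$, so \eqref{value} holds again. We now use $-\tilde w_\lambda$, plus a constant, as a subsolution.
\end{proof}

\begin{lemma}\label{path}
Suppose that $(\alpha,\beta)\cap E(\varphi)=\emptyset$, and let $\delta,r_*>0$. There is a continuous path in $X$, from a function with a zero to a constant at least $r_*$, along which each $\varrho$ satisfies
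\begin{equation}\label{adm}
\varphi(\varrho(s))\leq s+\delta\ \text{ for all }s,\qquad\text{or}\qquad\varphi(\varrho(s))\geq s-\delta\ \text{ for all }s.
\end{equation}
\end{lemma}

\begin{proof}
A constant $r$ satisfies \eqref{adm} whenever $\varphi(r)\notin(\alpha,\beta)$. This settles the case $\alpha=\beta$, so let $\alpha<\beta$.

If $\varphi>\alpha$ everywhere, pick $r'\geq r_*$ with $\varphi(r')\geq\beta$. Otherwise let $r''$ be the least $r$ such that $\varphi$ takes on $[0,r]$ both a value $\leq\alpha$ and a value $\geq\beta$, and let $r'$ be the last point before $r''$ with $\varphi(r')\notin(\alpha,\beta)$. In either situation,
\[
\varphi(r')\leq\alpha\ \text{ and }\ \max_{[0,r']}\varphi<\beta,\qquad\text{or}\qquad\varphi(r')\geq\beta\ \text{ and }\ \min_{[0,r']}\varphi>\alpha.
\]
In the first case take $\varrho_0\in X$ with values in $[0,r']$ that vanishes at $\beta$ and equals $r'$ for $s\leq\max_{[0,r']}\varphi$. In the second take $\varrho_0$ with values in $[0,r']$ that vanishes at $\alpha$ and equals $r'$ for $s\geq\min_{[0,r']}\varphi$. The segment in $X$ from $\varrho_0$ to the constant $r'$ satisfies \eqref{adm}. If $\varphi>\alpha$ everywhere, we are done.

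Otherwise we continue through increasing constants, and it remains to cross each component $(r_1,r_2)\subset(r',\infty)$ of $\{\alpha<\varphi<\beta\}$. We claim that $\varphi$ is monotone on $[r_1,r_2]$. If not, there are $t_1<t_2<t_3$ in this interval with $\varphi(t_2)$ strictly below, or strictly above, both $\varphi(t_1)$ and $\varphi(t_3)$. The minimum (resp.\ maximum) of $\varphi$ on $[t_1,t_3]$ then lies in $(\alpha,\beta)$. If $r_1\geq r''$, this value belongs to $E(\varphi)$ by the definition of $r''$. On the first component $(r',r'')$, the function $\varphi$ runs from one of $\alpha,\beta$ to the other, so a failure of monotonicity produces triples of both kinds. Comparing with $\varphi(r')$, we see that one of them again gives a value in $E(\varphi)$. This proves the claim.

Thus $\varphi$ runs monotonically from one of $\alpha,\beta$ to the other on each component. There are finitely many components, by continuity and coercivity. Inverting a strictly monotone approximation of $\varphi$ on $[r_1,r_2]$, we find $\psi\in X$ with values in $[r_1,r_2]$ and $|\varphi(\psi(s))-s|\leq\delta$. By monotonicity, the segments from $r_1$ to $\psi$ and from $\psi$ to $r_2$ satisfy \eqref{adm}.
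\end{proof}

\begin{proof}[Proof of Theorem \ref{levels}]
By comparison, $\overline{F_\varrho}(p)$ is $1$-Lipschitz in $\varrho$, and it is negative when $\varrho$ is a large constant. It is nonnegative when $\varrho$ has a zero. Indeed, for each $\iota>0$ there is then a ball on which $F_\varrho(q,\cdot,\omega)\geq-\iota$ for all $q$, and on this ball $-\lambda w_\lambda\geq-\iota$.

Suppose that $(\alpha,\beta)\cap E(\varphi)=\emptyset$. For each $\delta>0$, Lemma \ref{path} and the intermediate value theorem give a $\varrho$ that satisfies \eqref{adm} and $\overline{F_\varrho}(p)=0$. By Lemma \ref{sandwich}, either $H^+(p)\leq\mu+\delta$ or $H^-(p)\geq\mu-\delta$. For small $\delta$ this rules out $H^-(p)<\mu<H^+(p)$.
\end{proof}

\section{Homogenization and non-homogenization}\label{s6}

The random medium below is a Poisson variant of those in \cite{Zi,FS}. Its scales are widely separated, which makes the sequence $\epsilon_k$ deterministic. Each plate carries its own copy of the periodic potential, which makes the medium mixing.

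\begin{proposition}\label{random}
If $d\geq2$ and $G$ has saddles of arbitrarily small size, then $G$ is unstable.
\end{proposition}

\begin{proof}
Take a saddle $(W,\nu,\mu,I,J)$ of size at most $A$, and let $p_*\in I\cap J$. By increasing $\mu$ slightly and mollifying, we may assume that $W$ is smooth. By adding constants to $W$, $\nu$ and $\mu$, we may assume that $\nu=0$, so $-A\leq W\leq0$. Choose $\mu'>\mu$ such that $\oG_W\geq\mu'$ on $J$ and $G\geq\mu'$ at the endpoints of $J$. The function $\mathcal H(p,\theta)=\oG_{\theta W}(p)$ satisfies
\begin{equation}\label{order}
G(p)=\mathcal H(p,0)\leq\mathcal H(p,\theta)\leq\mathcal H(p,1)=\oG_W(p),\qquad0\leq\theta\leq1.
\end{equation}

\underline{Step 1: the medium.} For $k\geq1$ let $L_k=2^{k^2}$. Let $D_k$ be the closed $(d-1)$-dimensional disc of radius $L_k$ centered at $0$, orthogonal to $J$ for odd $k$ and to $I$ for even $k$. Let $P_k=D_k+\overline B_3$. Let $\Pi_k$ be independent Poisson processes in $\RR^d$ with intensities $k^{2d+1}L_k^{-d}$. For $z\in\Pi_k$ we call $z+P_k$ a \emph{plate} of level $k$. It is \emph{retained} if it meets no other plate of level $j\geq k$. Retained plates are pairwise disjoint.

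Take smooth functions $\theta_k$ with values in $[0,1]$, equal to $1$ on $D_k$, supported in $D_k+B_1$, and with derivatives bounded uniformly in $k$. Define
\[
\Theta(x)=\sum\theta_k(x-z),\qquad V(x,\omega)=\sum\theta_k(x-z)\,W(n(x-z)),
\]
where both sums run over the retained plates of \emph{odd} level. A unit ball meets the support of at most one term. Hence $|V|\leq A$, the derivatives of $V$ are uniformly bounded, and Lemma \ref{two} applies with $W_0=0$ and $W_1=W$. Fix $n$, independently of $\omega$, such that $2\delta_n<\mu'-\mu$. The field $V$ is a translation equivariant function of a stationary marked Poisson process, so it is stationary and mixing.

\underline{Step 2: plates near the origin.} The number of points of $\Pi_k$ in $B_{L_k/k^2}$ has mean $|B_1|k$. So there is none with probability $e^{-|B_1|k}$. The volume of $P_k+P_j$ is at most $CL_k^{d-1}$ if $j=k$, and at most $CL_kL_j^{d-1}$ if $j>k$. By the Mecke formula \cite{LP}, the expected number of these points whose plate is not retained is at most
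\[
Ck\Big(\frac{k^{2d+1}}{L_k}+\sum_{j>k}j^{2d+1}\frac{L_k}{L_j}\Big)\leq C\sum_{j\geq k}j^{2d+2}2^{-j}.
\]
Both bounds are summable in $k$. By the Borel-Cantelli lemma, almost surely for all large $k$ there is a retained plate $z_k+P_k$ with $|z_k|\leq L_k/k^2$. Let $\Sigma_k$ be the hyperplane containing $z_k+D_k$. On $\Sigma_k\cap B_{L_k/2}$ we have $\Theta=1$ if $k$ is odd, and $\Theta=0$ if $k$ is even.

\underline{Step 3: barriers.} Let $u$ and $\overline u$ be as in Lemma \ref{two}, with datum $p_*\cdot x$, and put $t_k=L_k/k$. For even $k$ consider
\[
p_*\cdot z_k+\min_{q\in I}q\cdot(x-z_k)-\mu t.
\]
At $t=0$ this function lies below $p_*\cdot x$. Off $\Sigma_k$ its gradient is an endpoint of $I$, and on $\Sigma_k$ its spatial superdifferential is $I$. By \eqref{order} and Definition \ref{saddle}, it is a subsolution of the equation for $\overline u$ in $B_{L_k/2}\times(0,\infty)$. Lemma \ref{local}(i) with $R=k/2$, together with $|z_k|\leq t_k/k$, gives
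\[
\overline u(0,t_k)/t_k\geq-\mu-o(1).
\]
For odd $k$, the function
\[
p_*\cdot z_k+\max_{q\in J}q\cdot(x-z_k)-\mu't
\]
is in the same way a supersolution that lies above $p_*\cdot x$ at $t=0$. So $\overline u(0,t_k)/t_k\leq-\mu'+o(1)$.

Let $\epsilon_k=1/t_k$. Then $u^{\epsilon_k}(0,1)=u(0,t_k)/t_k$, and Lemma \ref{two} gives the inequalities of Definition \ref{unstable} with $\mu_1=\mu+\delta_n<\mu_2=\mu'-\delta_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $E(\varphi)=\emptyset$, then $H^-=H^+$ by Theorem \ref{levels}, and (F3) gives (i). If $\varphi$ has a raised well, (ii) follows from Propositions \ref{radial} and \ref{random}. If it has a lowered peak, apply these propositions to $-\varphi$ and use \eqref{flip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uneven} and Corollary \ref{cor}]
The theorem follows from Propositions \ref{strict} and \ref{random}, with \eqref{flip} for the reversed inequalities. In the corollary, sufficiency is Theorem \ref{main}(i). If $E(\varphi)\neq\emptyset$, let $c>0$ be an extremum point that realizes a raised well or a lowered peak. This extremum is strict by hypothesis. By strict quasiconvexity, $K=\{\Psi\leq c\}$ is a strictly convex body with $\partial K=\{\Psi=c\}$, and $\Psi(K)=[0,c]$. So Theorem \ref{uneven} applies to $G=\varphi\circ\Psi$.
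\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} S. N. Armstrong and P. Cardaliaguet, Stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions. J. Eur. Math. Soc. 20 (2018), 797--864.

\bibitem{AS} S. N. Armstrong and P. E. Souganidis, Stochastic homogenization of level-set convex Hamilton-Jacobi equations. Int. Math. Res. Not. (2013), 3420--3449.

\bibitem{ATY1} S. N. Armstrong, H. V. Tran and Y. Yu, Stochastic homogenization of a nonconvex Hamilton-Jacobi equation. Calc. Var. Partial Differential Equations 54 (2015), 1507--1524.

\bibitem{ATY2} S. N. Armstrong, H. V. Tran and Y. Yu, Stochastic homogenization of nonconvex Hamilton-Jacobi equations in one space dimension. J. Differential Equations 261 (2016), 2702--2737.

\bibitem{BJ} E. N. Barron and R. Jensen, Semicontinuous viscosity solutions for Hamilton-Jacobi equations with convex Hamiltonians. Comm. Partial Differential Equations 15 (1990), 1713--1742.

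\bibitem{DS} A. Davini and A. Siconolfi, Exact and approximate correctors for stochastic Hamiltonians: the 1-dimensional case. Math. Ann. 345 (2009), 749--782.

\bibitem{Ev} L. C. Evans, Periodic homogenisation of certain fully nonlinear partial differential equations. Proc. Roy. Soc. Edinburgh Sect. A 120 (1992), 245--265.

\bibitem{FS} W. M. Feldman and P. E. Souganidis, Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations. J. Math. Pures Appl. 108 (2017), 751--782.

\bibitem{G1} H. Gao, Strain induced slowdown of front propagation in random shear flow via analysis of G-equations. Proc. Amer. Math. Soc. 144 (2016), 3063--3076.

\bibitem{G2} H. Gao, Random homogenization of coercive Hamilton-Jacobi equations in 1d. Calc. Var. Partial Differential Equations 55 (2016), no. 2.

\bibitem{G} H. Gao, Stochastic homogenization of certain nonconvex Hamilton-Jacobi equations. arXiv:1803.08633.

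\bibitem{Jin} G. Jin, Adding viscosity can destroy stochastic homogenization of quasiconvex Hamilton-Jacobi equations. arXiv:2612.01450.

\bibitem{John} F. John, Rotation and strain. Comm. Pure Appl. Math. 14 (1961), 391--413.

\bibitem{KY} E. Kosygina and A. Yilmaz, Loss of quasiconvexity in the periodic homogenization of viscous Hamilton-Jacobi equations. SIAM J. Math. Anal. 58 (2026), 4251--4275.

\bibitem{LP} G. Last and M. Penrose, Lectures on the Poisson Process. Cambridge University Press, 2017.

\bibitem{LPV} P.-L. Lions, G. C. Papanicolaou and S. R. S. Varadhan, Homogenization of Hamilton-Jacobi equations. Unpublished preprint, 1987.

\bibitem{QTY} J. Qian, H. V. Tran and Y. Yu, Min-max formulas and other properties of certain classes of nonconvex effective Hamiltonians. Math. Ann. 372 (2018), 91--123.

\bibitem{RT} F. Rezakhanlou and J. E. Tarver, Homogenization for stochastic Hamilton-Jacobi equations. Arch. Ration. Mech. Anal. 151 (2000), 277--309.

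\bibitem{So} P. E. Souganidis, Stochastic homogenization of Hamilton-Jacobi equations and some applications. Asymptot. Anal. 20 (1999), 1--11.

\bibitem{Zi} B. Ziliotto, Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample. Comm. Pure Appl. Math. 70 (2017), 1798--1809.

\end{thebibliography}
\end{document}
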